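\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Interior analyticity for kinetic Fokker--Planck equations\\ under a sharp growth condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of kinetic Fokker--Planck equations with analytic coefficients are real analytic in position and velocity if they grow no faster than $\exp(C|v|^3)$. The theorem is local in time and position and involves no initial or boundary condition. The growth condition is optimal, already for Kolmogorov's equation. As consequences, the transition densities and steady states of a Langevin process with an arbitrary analytic force are analytic, as are the heat kernel and the eigenforms of Bismut's hypoelliptic Laplacian on an analytic manifold. Velocity averages are less regular: for solutions with Maxwellian tails they belong to the Gevrey class of order $5/4$, and this order is optimal.
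\end{abstract}

\tableofcontents

\section{Introduction and Statement of Results}

The subject of this paper is the interior regularity of solutions of $Pu=f$, where $P$ is a kinetic Fokker--Planck operator,
\begin{equation}\label{P}
P=\p_t+v\cdot\nabla_x+F\cdot\nabla_v-\sum_{j,k=1}^n a_{jk}\p_{v_j}\p_{v_k}-\sum_{j=1}^n b_j\p_{v_j}-b_0 .
\end{equation}
Here $(t,x)$ lies in a small open subset of $\R^{1+n}$, while the velocity $v$ ranges over all of $\R^n$. The unknown $u$ takes values in $\C^m$. The coefficients depend on $(t,x,v)$; the $a_{jk}=a_{kj}$ and the components of $F$ are scalar, and $b_0,\dots,b_n$ are complex $m\times m$ matrices. We call $u$ a \emph{classical solution} if $u$, $\p_tu$, $\nabla_xu$, $\nabla_vu$ and $\nabla_v^2u$ are continuous.

Write $\jb v=(1+|v|^2)^{1/2}$. For $0<\delta\le1$, let $Q_\delta=\{(t,x):|t|<\delta,\ |x|<\delta\}$ and
\[
W_\delta=\{(t,x+iy,v+i\eta):\ (t,x)\in Q_\delta,\ v\in\R^n,\ |y|<\delta,\ |\eta|<\delta\jb v\}.
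\]
Let $\mathcal A(W_\delta)$ be the space of continuous functions on $W_\delta$ that are holomorphic in $(x+iy,v+i\eta)$ for each $t$. Our hypotheses involve two constants, $\Lambda\ge1$ and $0<\beta\le3$:
\begin{enumerate}
\item all coefficients of $P$ belong to $\mathcal A(W_\delta)$;
\item at real points, $F$ and $a=(a_{jk})$ are real and $a\ge\Lambda^{-1}I$;
\item on $W_\delta$ we have
\[
|a|\le\Lambda,\qquad |F|\le\Lambda\jb v^2,\qquad |b_0|+\sum_{j=1}^n|b_j|^2\le\Lambda\jb v^{\beta+1}.
\]
\end{enumerate}
For instance, these hold near any point, with $\beta=3$, if $a=a(x)$ is analytic and positive definite, $F$ is real, and $F,b_0,\dots,b_n$ are polynomials of degree at most two in $v$ with coefficients analytic in $x$.

The model for \eqref{P} is Kolmogorov's operator $\p_t+v\cdot\nabla_x-\Delta_v$ \cite{Ko}. For scalar equations with smooth coefficients, solutions are smooth by H\"ormander's theorem \cite{Ho67}. Derridj and Zuily \cite{DZ} proved local Gevrey regularity for H\"ormander operators. For $\p_t+v\cdot\nabla_x-a(t,x,v)\Delta_v$, Chen, Li and Xu \cite{CLX} obtained hypoellipticity in the Gevrey classes of order $s\ge3$. In contrast with the heat equation, a solution that is only defined near a point $(t,x,v)$ need not be analytic in the space variables.

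Analyticity is known for Cauchy problems in the whole space. Morimoto and Xu \cite{MX} treated the Kolmogorov model. Cao, Xu and Xu \cite{CXX} allowed a variable diffusion coefficient when $n=1$, and Cao and Xu \cite{CX} covered all dimensions and more general linear transport fields. These last two works assume that the coefficients other than the linear transport are bounded and uniformly analytic on the whole space. They rely on vector fields, with coefficients depending only on $t$, whose commutators with the transport field are explicit. They do not cover a domain with boundary, a curved manifold, or an unbounded or singular force. All of these situations lead to one question, which as far as we know has been open: \emph{is a solution analytic if the equation holds for all velocities, but only locally in time and position?} Our first two theorems answer it.

\begin{theorem}\label{main}
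Let $P$ satisfy assumptions 1--3, and let $A<A'$ be real numbers. There are $\delta'>0$ and $C>0$, depending only on $n,\delta,\Lambda,\beta,A,A'$, with the following property. Suppose that $f\in\mathcal A(W_\delta)$, that $u$ is a classical solution of $Pu=f$ in $Q_\delta\times\R^n$, and that
\[
|u|\le e^{A\jb v^\beta}\ \text{ on }Q_\delta\times\R^n,\qquad |f|\le e^{A\jb v^\beta}\ \text{ on }W_\delta .
\]
Then $u$ has an extension to $W_{\delta'}$ that is holomorphic in $(x+iy,v+i\eta)$, and
\begin{equation}\label{mainbound}
|u(t,x+iy,v+i\eta)|\le C\exp\left(A'\jb v^\beta+C\jb v^3|y|^2+C\jb v|\eta|^2\right).
\end{equation}
\end{theorem}

Taking $\beta=3$, we see that every solution of $Pu=0$ that is $O(e^{A|v|^3})$ for some $A$ is real analytic in $(x,v)$. No faster growth can be allowed.

\begin{theorem}\label{sharp}
Let $h:[0,\infty)\to[0,\infty)$ satisfy $h(s)/s^3\to\infty$ as $s\to\infty$. There is a smooth solution of $v\cdot\nabla_xu=\Delta_vu$ on $\R^{2n}$ with $|u(x,v)|\le e^{h(|v|)}$ that is not real analytic at the origin.
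\end{theorem}

The estimate \eqref{mainbound} also controls the macroscopic density, momentum and energy. These need not be analytic, even though $u$ is. Recall that a function belongs to the Gevrey class $G^s$ if its derivatives of order $k$ are locally bounded by $C^{k+1}(k!)^s$.

\begin{theorem}\label{averages}
In the setting of Theorem \ref{main}, suppose that $A<0$. Then, for every polynomial $\pi$, the function $x\mapsto\int\pi(v)u(t,x,v)\,dv$ belongs to $G^{s_\beta}$ near $x=0$, uniformly for small $t$, where
\[
s_\beta=\frac{3+\beta}{2\beta}.
\]
For $0<\beta\le2$ the order $s_\beta$ cannot be lowered, even for Kolmogorov's equation with $f=0$ and $\pi=1$. In particular, the optimal order for Maxwellian tails is $5/4$.
\end{theorem}

We do not address the optimality of $s_\beta$ for $2<\beta<3$.

\begin{example}
Let $O\subset\R^n$ be open, let $a(x)$ be real analytic and positive definite on $O$, and let $F(x,v)$ be a real polynomial of degree at most two in $v$ whose coefficients are analytic on $O$. Consider a process that obeys the Langevin equation
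\[
dx=v\,dt,\qquad dv=F(x,v)\,dt+\sqrt{2a(x)}\,dB_t
\]
while $x\in O$. It may be absorbed or reflected at $\p O$. The force need not be a gradient, and it may blow up at $\p O$ or at infinity, as Coulomb and Lennard-Jones forces do at collisions. The quadratic terms of $F$ accommodate Christoffel symbols. By It\^o's formula, the law of the process satisfies
\begin{equation}\label{FP}
\p_tu+v\cdot\nabla_xu+\nabla_v\cdot(Fu)=\nabla_v\cdot(a\nabla_vu)
\end{equation}
in the sense of distributions over $O$.
\end{example}

\begin{corollary}\label{langevin}
Let $I$ be an open interval. Let $u$ be a non-negative measure on $I\times O\times\R^n$ that solves \eqref{FP} and is finite on $L\times\R^n$ for every compact $L\subset I\times O$. Then $u$ has a smooth density that is real analytic in $(x,v)$. In particular, the transition probabilities at positive times, the invariant probability measures and the quasi-stationary distributions of the process have real analytic densities on $O\times\R^n$.
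\end{corollary}

\begin{example}\label{exB}
Let $M$ be a closed real analytic Riemannian manifold, and let $\mathcal B$ be Bismut's hypoelliptic Laplacian acting on differential forms on $T^*M$, for any fixed value of its parameter \cite{Bi}. Use analytic coordinates $x$ on $M$, fibre coordinates $v$ equal to a suitable constant multiple of the velocity, and the frame $dx,dv$. The Weitzenb\"ock formula of \cite{Bi} shows that $\p_t+\mathcal B$ has the form \eqref{P}. The matrix $a$ is a positive multiple of the inverse metric, and $F,b_0,\dots,b_n$ are polynomials of degree at most two in $v$ with analytic coefficients.
\end{example}

\begin{corollary}\label{bismut}
The generalized eigenforms of $\mathcal B$ are real analytic on $T^*M$. For every $t>0$, the kernel of $e^{-t\mathcal B}$ is real analytic on $T^*M\times T^*M$.
\end{corollary}

\begin{remark}
Compared with the local result of \cite{CLX}, Theorem \ref{main} lowers the Gevrey order in $(x,v)$ from $3$ to $1$. It does so under hypotheses at large velocities, and Theorem \ref{sharp} shows that the hypothesis on $u$ is necessary. Compared with \cite{CXX,CX}, for operators of the form \eqref{P}, it needs no initial condition and no information outside a small set of positions, and it allows unbounded coefficients and systems. As for the heat equation, analyticity in $t$ is false; the functions $\cK_j$, $j\ge3$, of Section \ref{secopt} are counterexamples.
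\end{remark}

We now describe the proof. We add $-\e\Delta_{t,x}$ to $P$ and solve a Dirichlet problem in an ellipsoid whose length in the $v$-directions is of order $\e^{-1/2}$. The solutions $u_\e$ converge to $u$. Because the ellipsoid is so long, Zerner's theorem \cite{Ze} continues them holomorphically to a region whose width does not shrink as $\e\to0$. That theorem gives no bounds. We obtain bounds from a maximum principle for $|u_\e|^2e^{-\psi}$ in the complex domain, which applies when the weight $\psi$ satisfies a Hamilton--Jacobi inequality. For Kolmogorov's operator the relevant expression is
\begin{equation}\label{model}
\p_t\psi+v\cdot\nabla_x\psi+\eta\cdot\nabla_y\psi-\Delta_v\psi-|\nabla_v\psi|^2+\tfrac14|\nabla_\eta\psi|^2,
\end{equation}
and it has to be positive. The last term comes from the Cauchy--Riemann equations. Our weight blows up on the boundary of a tube whose cross-sections are ellipsoids in $(y,\eta)$. The ellipsoids are tilted so that $\eta\cdot\nabla_y\psi>0$ at the non-real points where $\nabla_\eta\psi=0$. A particle with velocity $v$ leaves $Q_\delta$ in a time of order $|v|^{-1}$, so the tilt must be of order $|v|$. Balancing the terms of \eqref{model} then gives a weight of size $|v|^3$.

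Several ingredients have precedents. Exponential weights on holomorphic functions, adapted to an operator through a Hamilton--Jacobi equation, were used by Sj\"ostrand \cite{Sj} for analytic regularity at multiple characteristics. Related phase space weights were used by H\'erau, Sj\"ostrand and Stolk \cite{HSS} for the Kramers--Fokker--Planck operator. Quadratic forms with a cross term between position and velocity are the basic device of hypocoercivity \cite{He,Vi}. The last term of \eqref{model} can be viewed as an imaginary control acting on the velocity; a real control plays a similar role in the coupling of Guillin and Wang \cite{GW}. The example in Theorem \ref{sharp} superposes separated solutions, in the manner of Baouendi and Goulaouic \cite{BG}.

Section \ref{secmax} contains the maximum principle and the construction of the weights. In Section \ref{secext} we construct the functions $u_\e$ and extend them. Theorem \ref{main} and the two corollaries are proved in Section \ref{secend}, and Theorems \ref{sharp} and \ref{averages} in Section \ref{secopt}.

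\section{A Maximum Principle in the Complex Domain}\label{secmax}

Until the end of the proof of Theorem \ref{main}, the letters $t,x,y,v,\eta$ denote real variables and $\mu=\jb v$. We use three parameters: a small radius $R>0$, a viscosity $0<\e\le R^2$, and a width $0<\theta\le1$. Positive constants $C,c$, and the constants in $O(\cdot)$, depend only on $n,\delta,\Lambda,\beta,A,A'$. In particular, they are independent of $R,\e,\theta$. We shall decrease $R$ finitely many times in terms of these constants, starting with $R<\delta/16$.

We first regularize $P$. Restrict the coefficients of $P$, and $f$, to $|t|\le\delta/2$, extend them to be independent of $t$ on each of the half-lines $\pm t\ge\delta/2$, and convolve in $t$ with $(\pi\e)^{-1/2}e^{-t^2/\e}$. The resulting functions $a_\e,F_\e,b_{j,\e},f_\e$ are holomorphic in all variables and entire in the time variable. For real $t$ they satisfy the same bounds, reality and positivity conditions as before. As $\e\to0$ they converge locally uniformly to the original functions for $|t|<\delta/2$. Let $P_\e$ be the operator \eqref{P} with these coefficients, plus the term $-\e(\p_t^2+\Delta_x)$.

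Define
\begin{align*}
E&=\{(t,x,v):\ t^2+|x|^2+\e|v|^2<4R^2\},\\
K&=\{(t,x+iy,v+i\eta):\ (t,x,v)\in\overline E,\ |y|\le4R^2,\ |\eta|\le4R^2\mu\}.
\end{align*}
On $K$ we have
\begin{equation}\label{epsmu}
\e\mu^2\le5R^2 .
\end{equation}
Apply Cauchy's inequalities on balls of radius $c$ in position and $c\mu$ in velocity. They show that on $K$ the matrix $a_\e$ differs from its value at the real point $(t,x,v)$ by $O(|y|+|\eta|/\mu)=O(R^2)$. For small $R$, the principal square root $\sigma=a_\e^{1/2}$ is therefore defined and symmetric. The same argument applies to $F_\e$, and we obtain
\begin{equation}\label{sigma}
|\sigma|+|\sigma^{-1}|+|(\Re\sigma)^{-1}|\le C,\qquad |\Im\sigma|+\mu^{-2}|\Im F_\e|\le C\Big(|y|+\frac{|\eta|}{\mu}\Big).
\end{equation}
Let $\sigma_1,\dots,\sigma_n$ be the columns of $\sigma$. We introduce the real vector fields
\[
Y=\p_t+v\cdot\nabla_x+\eta\cdot\nabla_y+\Re F_\e\cdot\nabla_v+\Im F_\e\cdot\nabla_\eta,\qquad V_0=\sqrt\e\,\p_t,
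\]
and, for $1\le j\le n$,
\begin{align*}
V_j&=\sqrt\e\,\p_{x_j}, & V_{n+j}&=\Re\sigma_j\cdot\nabla_v+\Im\sigma_j\cdot\nabla_\eta,\\
JV_j&=\sqrt\e\,\p_{y_j}, & JV_{n+j}&=-\Im\sigma_j\cdot\nabla_v+\Re\sigma_j\cdot\nabla_\eta .
\end{align*}
We write $\psi''(V,V)$ for the Euclidean Hessian of $\psi$ evaluated on the vector $V$, so the coefficients of $V$ are not differentiated. For a real function $\psi$, set
\[
\cH_0[\psi]=Y\psi-\sum_{l=0}^{2n}\Big(\psi''(V_l,V_l)+(V_l\psi)^2\Big),\qquad
\cH[\psi]=\cH_0[\psi]+\frac14\sum_{l=1}^{2n}(JV_l\psi)^2 .
\]
At real points, $Y$ and the $V_l$ are tangent to the real space. There $\cH_0[\psi]$ depends only on the restriction of $\psi$ to that space.

\begin{proposition}\label{maxp}
There is a constant $C_0$ such that the following hold for $C^2$ functions $g$ and $\psi$, with values in $\C^m$ and $\R$ respectively.
\begin{enumerate}
\item[(a)] Let $g$ and $\psi$ be defined in a real neighborhood of a point of $E$. If $|g|^2e^{-\psi}$ has a local maximum at this point and $\cH_0[\psi]\ge C_0\mu^{\beta+1}$ there, then $|g|\le|P_\e g|$ at this point.
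\item[(b)] Let $g$ and $\psi$ be defined in a neighborhood in $\R\times\C^{2n}$ of a point of $K$, with $g$ holomorphic in $(x+iy,v+i\eta)$. If $|g|^2e^{-\psi}$ has a local maximum at this point and $\cH[\psi]\ge C_0\mu^{\beta+1}$ there, then $|g|\le|P_\e g|$ at this point.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\sigma\sigma^T=a_\e$. Using the Cauchy--Riemann equations in case (b), we find in both cases that
\[
P_\e g=Yg-\sum_{l=0}^{2n} g''(V_l,V_l)-\sum_{j=1}^nb_{j,\e}\p_{v_j}g-b_{0,\e}g,\qquad |\nabla_vg|^2\le C\sum_{j=1}^n|V_{n+j}g|^2 .
\]
Put $U=|g|^2$. Assumption 3 and Young's inequality give, for a suitable $C_0$,
\begin{equation}\label{subsol}
\begin{aligned}
YU-\sum_lU''(V_l,V_l)&=2\Re\Big\langle P_\e g+\sum_{j=1}^nb_{j,\e}\p_{v_j}g+b_{0,\e}g,\ g\Big\rangle-2\sum_l|V_lg|^2\\
&\le|P_\e g|^2+(C_0-1)\mu^{\beta+1}U-\sum_l|V_lg|^2 .
\end{aligned}
\end{equation}
We may assume that $U>0$ at the maximum point. There $dU=U\,d\psi$, and $U''(V,V)\le U(\psi''(V,V)+(V\psi)^2)$ for every tangent vector $V$. The left side of \eqref{subsol} is thus at least $U\cH_0[\psi]$, which proves (a).

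In case (b) we also have $JV_lg=iV_lg$ for $l\ge1$. Hence $U|JV_l\psi|=|JV_lU|\le2|V_lg||g|$, that is, $|V_lg|^2\ge\frac14U(JV_l\psi)^2$. Now \eqref{subsol} gives $U\cH[\psi]\le|P_\e g|^2+(C_0-1)\mu^{\beta+1}U$, and (b) follows.
\end{proof}

Our weight is a sum of two terms. The first depends only on $(t,x,v)$ and controls large velocities. With $\kappa=A'-A$, let
\[
\psi_0=(2A+\kappa)\mu^\beta+\frac{\kappa}{4R}\,\mu^{\beta-1}(t+x\cdot v).
\]
Since $|t+x\cdot v|\le2R\mu$ on $\overline E$, we have there
\begin{equation}\label{psi0size}
(2A+\kappa/2)\mu^\beta\le\psi_0\le2A'\mu^\beta .
\end{equation}

\begin{proposition}\label{realweight}
On $K$ we have
\begin{equation}\label{psi0est}
Y\psi_0\ge\Big(\frac\kappa{4R}-C\Big)\mu^{\beta+1},\qquad |\psi_0''(V_l,V_l)|,\ (V_l\psi_0)^2,\ (JV_l\psi_0)^2\le C\mu^{\beta+1}.
\end{equation}
The same holds for $\psi_0+\mu^\beta$. If $R$ is small, both functions therefore satisfy $\cH_0[\,\cdot\,]\ge C_0\mu^{\beta+1}$ on $E$.
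\end{proposition}

\begin{proof}
We have $Y(t+x\cdot v)=\mu^2+x\cdot\Re F_\e=(1+O(R))\mu^2$ and $Y\mu=O(\mu^2)$. This gives the first estimate. Next, $|\nabla_v\psi_0|\le C\mu^{\beta-1}$ and $|\nabla_v^2\psi_0|\le C\mu^{\beta-2}$. The function $\psi_0$ is affine in $(t,x)$, and by \eqref{epsmu},
\[
\sqrt\e\,|\nabla_{t,x}\psi_0|\le C\sqrt\e\,\mu^\beta/R\le C\mu^{\beta-1}.
\]
The other estimates follow because $2\beta-2\le\beta+1$ when $\beta\le3$. Adding $\mu^\beta$ only changes the constants.
\end{proof}

The second term confines us to a complex tube. Set
\[
r=R^2-t^2-|x|^2-\e|v|^2 .
\]
Where $r>0$, define
\[
p=\frac{y}{\theta r^2},\qquad \omega=\frac{\eta}{\theta\mu r},\qquad w=\omega-p,\qquad q=|p|^2+|w|^2 .
\]
The tube is $\Omega_\theta=\{r>0,\ q<1\}$. It is a bounded open subset of $\R\times\C^{2n}$ contained in $K$. On $\Omega_\theta$ we put
\[
\psi_1=N\,G(q),\qquad N=1+\theta^2\mu^3,\qquad G(q)=\frac q{1-q}.
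\]

\begin{proposition}\label{complexweight}
If $R$ is small, then $\cH[\psi_0+\psi_1]\ge C_0\mu^{\beta+1}$ on $\Omega_\theta$ for all $0<\e\le R^2$ and $0<\theta\le1$.
\end{proposition}

\begin{proof}
On $\Omega_\theta$ we have $0<r\le R^2$ and $|\omega|\le\sqrt{2q}$. By \eqref{sigma},
\begin{equation}\label{imsmall}
|\Im\sigma|+\mu^{-2}|\Im F_\e|\le C\theta r\sqrt q .
\end{equation}
We shall measure errors by
\[
\Gamma=\e|\nabla_yq|^2+|\nabla_\eta q|^2=\frac{4\e|p-w|^2}{\theta^2r^4}+\frac{4|w|^2}{\theta^2\mu^2r^2}.
\]
Using $q\le2|p-w|^2+3|w|^2$ and \eqref{epsmu}, we get
\begin{equation}\label{Gamma}
4|w|^2\le\theta^2\mu^2r^2\,\Gamma,\qquad \frac{\e q}{r^2}\le C(r^2+\e\mu^2)\Gamma\le CR^2\Gamma .
\end{equation}

\emph{Step 1: the transport of $q$.} We have $Yr=-2(t+x\cdot v)-2\e v\cdot\Re F_\e=O(R\mu)$ by \eqref{epsmu}, and $Y\mu=O(\mu^2)$. With \eqref{imsmall}, this gives
\begin{align*}
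Yp&=\frac{\eta}{\theta r^2}-\frac{2Yr}{r}\,p=\frac\mu r\big(p+w+O(R\sqrt q)\big),\\
Y\omega&=\frac{\Im F_\e}{\theta\mu r}-\Big(\frac{Yr}r+\frac{Y\mu}\mu\Big)\omega=\frac\mu r\,O(R\sqrt q).
\end{align*}
Therefore, for small $R$,
\begin{equation}\label{Yq}
Yq=2(p-w)\cdot Yp+2w\cdot Y\omega=\frac{2\mu}r\big(|p|^2-|w|^2+O(Rq)\big)\ge\frac\mu r\big(q-4|w|^2\big).
\end{equation}

\emph{Step 2: first derivatives of $q$.} Viewed as a function of $(y,\eta,r,\mu)$, the quantity $q$ satisfies $|\p_rq|\le Cq/r$ and $|\p_\mu q|=2|w\cdot\omega|/\mu\le C|w|/\mu$. Moreover $|\nabla_{t,x}r|\le2R$ and $|\nabla_vr|\le2R\sqrt\e$. By \eqref{Gamma},
\[
\e|\nabla_{t,x}q|^2+|\nabla_vq|^2\le C\frac{\e q}{r^2}+C\frac{|w|^2}{\mu^2}\le CR^2\Gamma .
\]
Since $|\Im\sigma|\le CR^2$ and $|(\Re\sigma)^{-1}|\le C$, it follows for small $R$ that
\begin{equation}\label{Vq}
\sum_{l=0}^{2n}(V_lq)^2\le CR^2\Gamma,\qquad \sum_{l=1}^{2n}(JV_lq)^2\ge c\,\Gamma .
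\end{equation}

\emph{Step 3: second derivatives of $q$.} Fix a point, and let dots denote derivatives at that point along the straight line with velocity $V_l$. Then
\[
|\dot r|\le C\sqrt\e,\quad|\ddot r|\le C\e,\quad|\dot\mu|\le C,\quad|\ddot\mu|\le C/\mu,\quad|\dot\eta|\le C\theta r\sqrt q,\quad \dot y=\ddot y=\ddot\eta=0 .
\]
With $\lambda=\sqrt\e/r+1/\mu$, we deduce that $|\dot p|+|\dot\omega|\le C\lambda\sqrt q$ and $|\ddot p|+|\ddot\omega|\le C\lambda^2\sqrt q$. By \eqref{Gamma},
\begin{equation}\label{VVq}
|q''(V_l,V_l)|\le C\lambda^2q\le CR^2\Gamma+Cq .
\end{equation}

\emph{Step 4: the weight.} We use the elementary inequalities
\begin{gather*}
G'\ge1,\qquad 0\le G''\le2(G')^2,\qquad G\le qG',\qquad G^2\le qG',\\
\max(1,\theta^2\mu^3)\le N\le2\mu^3,\qquad|\nabla_vN|\le3N/\mu,\qquad|\nabla_v^2N|\le CN .
\end{gather*}
The two favorable terms will be
\[
X=NG'\,\frac{\mu q}{r},\qquad Z=(NG')^2\,\Gamma .
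\]
By \eqref{Yq}, \eqref{Gamma} and $|YN|\le C\mu N$,
\[
Y\psi_1\ge X-NG'\theta^2\mu^3r\,\Gamma-C\mu NG\ge X-rZ-CrX .
\]
Since $G^2|\nabla_vN|^2\le18\mu NqG'=18rX$, the estimates \eqref{Vq} yield
\[
\sum_{l=0}^{2n}(V_l\psi_1)^2\le CR^2(X+Z),\qquad\sum_{l=1}^{2n}(JV_l\psi_1)^2\ge cZ-CR^2X .
\]
Finally,
\[
\psi_1''(V_l,V_l)=NG''(V_lq)^2+NG'q''(V_l,V_l)+2G'(V_lN)(V_lq)+GN''(V_l,V_l).
\]
By \eqref{Vq} and \eqref{VVq}, the first, second and fourth terms are $O(R^2(X+Z))$. The third is at most $CNG'|V_lq|\le1+CR^2Z$.

We combine these bounds with \eqref{psi0est}, using $\frac12s_1^2-s_2^2\le(s_1+s_2)^2\le2s_1^2+2s_2^2$ for the quadratic terms. The result is
\[
\cH[\psi_0+\psi_1]\ge\Big(\frac\kappa{4R}-C\Big)\mu^{\beta+1}+(1-CR^2)X+(c-CR^2)Z .
\]
For small $R$ the right side is at least $C_0\mu^{\beta+1}$.
\end{proof}

\section{Holomorphic Extension of the Regularized Solutions}\label{secext}

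Part (b) of Proposition \ref{maxp} applies only to functions already known to be holomorphic. In this section we approximate the solution $u$ of Theorem \ref{main} by such functions. Note that $E$ increases to $\{t^2+|x|^2<4R^2\}\times\R^n$ as $\e\to0$.

\begin{proposition}\label{approx}
For all small $\e$ there is a real analytic solution $u_\e$ of $P_\e u_\e=f_\e$ in $E$ with $|u_\e|^2\le e^{\psi_0}$. These solutions can be chosen so that $u_\e\to u$ pointwise as $\e\to0$.
\end{proposition}

\begin{proof}
Let $g\in C^2(E)\cap C(\overline E)$. Propositions \ref{maxp}(a) and \ref{realweight} give
\begin{equation}\label{realmax}
\sup_E|g|^2e^{-\psi_0}\le\max\Big(\sup_{\p E}|g|^2e^{-\psi_0},\ \sup_E|P_\e g|^2e^{-\psi_0}\Big).
\end{equation}
The principal part of $P_\e$ is scalar, real and elliptic on $\overline E$. With zero Dirichlet data it is an isomorphism from $C^{2,1/2}$ onto $C^{0,1/2}$ \cite[Theorem 6.14]{GT}, and the lower order terms are a compact perturbation. By \eqref{realmax} and the Fredholm alternative, the Dirichlet problem for $P_\e$ is uniquely solvable for smooth data.

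Let $\tilde u_\e$ be the convolution of $u$, in all variables, with a standard mollifier of radius $\e^{1/4}$. For small $\e$ it is smooth near $\overline E$. Since $\jb{v+v'}/\jb v\to1$ uniformly in $v$ as $v'\to0$, the lower bound in \eqref{psi0size} shows that $|\tilde u_\e|^2\le e^{\psi_0}$ on $\overline E$ for small $\e$. Define $u_\e$ by
\[
P_\e u_\e=f_\e\ \text{ in }E,\qquad u_\e=\tilde u_\e\ \text{ on }\p E .
\]
Then $|u_\e|^2\le e^{\psi_0}$ by \eqref{realmax}. As a solution of an elliptic system with analytic coefficients and analytic right side, $u_\e$ is real analytic in $E$ \cite{MN}.

Let $g_\e=u_\e-\tilde u_\e$. On bounded sets of velocities, $\e\Delta_{t,x}\tilde u_\e=O(\e^{1/2})$, with a constant depending on the set. Since $u$ is a classical solution, $P_\e g_\e=f_\e-P_\e\tilde u_\e$ therefore tends to $0$ uniformly on $\overline E\cap\{\mu\le L\}$ for each fixed $L$. Consider
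\[
M_\e=\max_{\overline E}|g_\e|^2e^{-\psi_0-\mu^\beta}.
\]
If $M_\e>0$, the maximum is attained at an interior point. If $\mu\ge L$ at this point, then $M_\e\le4e^{-L^\beta}$. Otherwise Propositions \ref{maxp}(a) and \ref{realweight} give
\[
M_\e\le\sup_{\overline E\cap\{\mu\le L\}}|P_\e g_\e|^2e^{-\psi_0-\mu^\beta}.
\]
Letting $\e\to0$ and then $L\to\infty$, we find that $M_\e\to0$. As $\psi_0$ is independent of $\e$ and $\tilde u_\e\to u$, the proof is complete.
\end{proof}

We shall use Zerner's theorem in the following form; see \cite{Ze} and \cite[Theorem 9.4.7]{Ho}. Suppose that an open subset of $\C^d$ is given near a boundary point $z_0$ by $\varrho<0$, where $\varrho$ is $C^1$. Let $\mathcal L$ be a differential operator with holomorphic coefficients near $z_0$, whose principal symbol is scalar and does not vanish at $(z_0,\p\varrho(z_0))$. If $g$ is holomorphic in the open set and $\mathcal Lg$ extends holomorphically to a neighborhood of $z_0$, then so does $g$. The references treat scalar equations. The proof solves a non-characteristic Cauchy problem on a nearby complex hyperplane by the Cauchy--Kovalevskaya theorem, and it is unchanged when the lower order coefficients are matrices.

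\begin{proposition}\label{zerner}
If $R$ is small, then each $u_\e$ extends holomorphically to an open subset of $\C^{1+2n}$ that contains $\overline{\Omega_\theta}$ for every $0<\theta\le1$. The extension satisfies $P_\e u_\e=f_\e$.
\end{proposition}

\begin{proof}
Fix $\e$, and let the time variable $t+i\tau$ be complex as well. Put $\tilde r=r+R^2$, so that $D=\{\tilde r>0\}$ is a real ellipsoid with $\overline D\subset E$. For $0<\gamma\le1$ and $0<s\le2$, let
\[
\nu=\Big(\frac{\tau^2}{\gamma^2}+|y|^2+\frac{|\eta|^2}{\mu^2}\Big)^{1/2},\qquad \cG_s=\{(t,x,v)\in D,\ \nu<s\tilde r\}.
\]
Each $\cG_s$ is a bounded connected open set, and it contains the segment joining any of its points to the real part of that point. On $\overline{\Omega_\theta}$ we have $\tau=0$ and $\nu\le\sqrt3\,r<2\tilde r$, so $\overline{\Omega_\theta}\subset\cG_2$. On $\overline{\cG_2}$ we have $\nu\le4R^2$. We choose $\gamma$ so small, depending on $\e$, that on $\overline{\cG_2}$ the matrix $a_\e$ still differs by at most $CR^2$ from its value at $(t,x,v)$.

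We claim that $\p\cG_s$ is non-characteristic for $P_\e$ at every point where $\nu>0$. Near such a point, $\varrho=\nu-s\tilde r$ is a smooth defining function. Write $\zeta=2\p\varrho=\xi-i\xi'$, where $\xi=\nabla_{t,x,v}\varrho$ and $\xi'=\nabla_{\tau,y,\eta}\varrho$. Direct differentiation gives
\[
|\xi_{t,x}|\le CR,\qquad|\xi_v|\le\frac{|\eta|}\mu|\xi'_\eta|+CR\sqrt\e,\qquad|\xi'_{\tau,y}|^2+\mu^2|\xi'_\eta|^2\ge1 .
\]
For small $R$ we have $\Re(a_\e\zeta_v\cdot\zeta_v)\le C|\xi_v|^2-c|\xi'_\eta|^2$ and $\e\mu^2\le1$. Since $|\eta|/\mu\le4R^2$, it follows that
\[
\Re\big(a_\e\zeta_v\cdot\zeta_v+\e\,\zeta_{t,x}\cdot\zeta_{t,x}\big)\le-c\big(|\xi'_\eta|^2+\e|\xi'_{\tau,y}|^2\big)+CR^2\e\le-(c-CR^2)\e<0 .
\]
This proves the claim, under a smallness condition on $R$ that is independent of $\e$.

Because $u_\e$ is analytic near $\overline D$, it extends to $\cG_s$ for small $s$. Let $s_*$ be the supremum of the $s\le2$ for which it extends. Then $u_\e$ extends to $\cG_{s_*}$, and the equation persists there by analytic continuation. Every boundary point of $\cG_{s_*}$ is the center of a ball carrying a holomorphic function that agrees with $u_\e$ on the intersection of the ball with $\cG_{s_*}$. Where $\nu>0$ this is Zerner's theorem. Where $\nu=0$ the point lies in $\p D\subset E$, and we use the Taylor series of $u_\e$.

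Shrink each of these balls by a factor of three. If two of the shrunken balls meet, the smaller one lies in the original ball of the other. The two functions then agree on the smaller ball, because they agree on its intersection with $\cG_{s_*}$. The local extensions thus define a holomorphic function near the compact set $\overline{\cG_{s_*}}$. This forces $s_*=2$.
\end{proof}

\section{The Conclusion of the Proof of Theorem \ref{main}}\label{secend}

We now fix $R$ so small that the results of Sections \ref{secmax} and \ref{secext} hold.

\begin{proposition}\label{uniform}
For all small $\e$ and all $0<\theta\le1$, we have $|u_\e|^2\le e^{\psi_0+\psi_1}$ on $\Omega_\theta$.
\end{proposition}

\begin{proof}
By Proposition \ref{zerner}, $u_\e$ is continuous on the compact set $\overline{\Omega_\theta}$. Since $\psi_1\ge0$, the supremum $S$ of $|u_\e|^2e^{-\psi_0-\psi_1}$ over $\Omega_\theta$ is finite. Take a maximizing sequence that converges to a point $z\in\overline{\Omega_\theta}$.

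If $r(z)=0$, then $z$ is a real point of $E$, and $S\le1$ by Proposition \ref{approx}. If $r(z)>0$ and $q(z)=1$, then $\psi_1\to\infty$ along the sequence, so $S=0$. In the remaining case $z$ is an interior maximum. Propositions \ref{maxp}(b) and \ref{complexweight}, together with \eqref{psi0size}, then give $|u_\e|^2\le|f_\e|^2\le e^{\psi_0}$ at $z$. Again $S\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let
\[
T_\theta=\{t^2+|x|^2<R^2/4,\ v\in\R^n,\ |y|<\theta R^4/16,\ |\eta|<\theta R^2\mu/8\}.
\]
On any compact subset of $T_\theta$ we have $r>R^2/2$ once $\e$ is small. Then $|p|<1/4$ and $|\omega|<1/4$, so $q<5/16$ and $G(q)<1$. On such a subset, Proposition \ref{uniform} and \eqref{psi0size} give
\begin{equation}\label{thetabound}
|u_\e|^2\le\exp\big(2A'\mu^\beta+1+\theta^2\mu^3\big)
\end{equation}
for all small $\e$.

Take $\theta=1$ and fix $t$. On the corresponding slice of $T_1$, which is connected, the holomorphic functions $u_\e(t,\cdot)$ are locally uniformly bounded as $\e\to0$. They converge to $u(t,\cdot)$ at real points. By Montel's theorem and the identity theorem, they converge locally uniformly to a holomorphic extension of $u(t,\cdot)$. This extension satisfies \eqref{thetabound} on $T_\theta$ for every $0<\theta\le1$.

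Put $\delta'=R^4/32$. A point of $W_{\delta'}$ lies in $T_\theta$ whenever $\theta_0<\theta\le1$, where $\theta_0=16R^{-4}(|y|+|\eta|/\mu)<1$. Letting $\theta$ decrease to $\theta_0$, we obtain \eqref{mainbound}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{langevin}]
The measure $u$ has a smooth density by H\"ormander's theorem \cite{Ho67}. To apply Theorem \ref{main} we need a pointwise bound, for which we use the upper bound for sub-solutions in \cite[Section 2]{GM}. It states in particular that a smooth function $g\ge0$ satisfying
\[
\p_tg+v\cdot\nabla_xg\le\nabla_v\cdot(\tilde a\nabla_vg)+\tilde b\cdot\nabla_vg
\]
near the closure of $\mathcal Q=(-1,0]\times\{|x|<1\}\times\{|v|<1\}$ obeys $g(0)\le C\|g\|_{L^1(\mathcal Q)}$. The constant depends only on $n$, the ellipticity bounds of $\tilde a$, and $\sup|\tilde b|$.

Let $(t_0,x_0)$ range over a compact subset of $I\times O$, let $v_0\in\R^n$, and put $\ell=c\jb{v_0}^{-2}$ with $c$ small. On the region corresponding to $\mathcal Q$ under the change of variables below, $\ell F$ and $\ell^2\nabla_v\cdot F$ are bounded uniformly in $v_0$. Hence, for large $C_1$,
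\[
g(t,x,v)=e^{-C_1t}\,u(t_0+\ell^2t,\ x_0+\ell^2tv_0+\ell^3x,\ v_0+\ell v)
\]
is such a sub-solution, with uniform constants. The finiteness of the mass gives $u(t_0,x_0,v_0)\le C\ell^{-4n-2}\le C'\jb{v_0}^{8n+4}$. Theorem \ref{main} with $\beta=3$ now applies to a constant multiple of $u$ near each point of $I\times O$. For a quasi-stationary distribution $u_0$ with absorption rate $\lambda$, apply this to $e^{-\lambda t}u_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bismut}]
We use two facts from \cite[Chapters 3 and 15]{BL}. The generalized eigenforms of $\mathcal B$ are smooth and rapidly decreasing in the fibre variable. The heat kernel is smooth and rapidly decreasing in both fibre variables, locally uniformly in $t>0$.

If $(\mathcal B-\lambda)^k\phi=0$, then $u=e^{-\lambda t}\sum_{j<k}(-t)^j(\mathcal B-\lambda)^j\phi/j!$ solves $(\p_t+\mathcal B)u=0$ and equals $\phi$ at $t=0$. By Example \ref{exB} and Theorem \ref{main} with $\beta=3$, the form $\phi$ is analytic.

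The theorem also applies to the heat kernel in its first argument, with bounds that are locally uniform in the second. The transpose of $\mathcal B$ has the same local form after the substitution $v\mapsto-v$, so the roles of the two arguments can be exchanged. A function that satisfies locally uniform analytic estimates in each of two groups of variables is jointly analytic \cite{Br}.
\end{proof}

\section{Optimality and Velocity Averages}\label{secopt}

\begin{proof}[Proof of Theorem \ref{sharp}]
The entire function
\[
\varphi(z)=\sum_{k=0}^\infty\frac{i^kz^{3k}}{\prod_{l=1}^k3l(3l-1)}
\]
satisfies $\varphi''=iz\varphi$ and $\varphi(0)=1$. The denominators are at least $(2k)!$, so $|\varphi(z)|\le\exp(|z|^{3/2})$. For $\lambda>0$, the function $e^{i\lambda x_1}\varphi(\lambda^{1/3}v_1)$ solves $v\cdot\nabla_xu=\Delta_vu$.

For $j\ge1$, choose $s_j$ such that $h(s)\ge js^3/2$ for $s\ge s_j$. Then choose an integer $k_j\ge\max(2j,4js_j^3)$, and put $\lambda_j=jk_j$. We have
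\[
\lambda_j^{1/2}s^{3/2}\le k_j/2+h(s),\qquad s\ge0 .
\]
For $s\ge s_j$ this follows from the arithmetic-geometric mean inequality, and for $s\le s_j$ from the choice of $k_j$. The series
\[
u(x,v)=\sum_{j=1}^\infty e^{-k_j}e^{i\lambda_jx_1}\varphi(\lambda_j^{1/3}v_1)
\]
therefore converges locally uniformly, and $|u|\le e^{h(|v|)}\sum_je^{-j}\le e^{h(|v|)}$. Its sum solves the equation, and it is smooth by hypoellipticity. Since $\lambda_j\le k_j^2$, we may differentiate $u(x,0)$ term by term. This gives
\[
|\p_{x_1}^{k_j}u(0,0)|=\sum_le^{-k_l}\lambda_l^{k_j}\ge(j/e)^{k_j}\,k_j!
\]
for every $j$, so $u$ is not analytic at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{averages}]
Take $A'=A/2<0$ in \eqref{mainbound}, and let $|\alpha|=k\ge1$. Apply Cauchy's inequalities in $x$ on a polydisc of radius $c\min(1,(k/\mu^3)^{1/2})$, where $\mu=\jb v$. On $Q_{\delta'/2}\times\R^n$ we obtain
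\[
|\p_x^\alpha u|\le C^{k+1}\big(k^k+k^{k/2}\mu^{3k/2}\big)e^{A'\mu^\beta}.
\]
Since $\int|\pi(v)|\mu^{3k/2}e^{A'\mu^\beta}dv\le C^{k+1}k^{3k/(2\beta)}$ and $s_\beta=\frac12+\frac3{2\beta}\ge1$, the first assertion follows.

For the second, let $0<\beta\le2$ and suppose first that $n=1$. Kolmogorov's fundamental solution \cite{Ko} is
\[
\cK(s,x,v)=\frac{\sqrt3}{2\pi s^2}\exp\Big(-\frac{v^2}{4s}-\frac{3(x-sv/2)^2}{s^3}\Big),\qquad s>0,
\]
with $\cK=0$ for $s\le0$. For $s>0$, its integral in $v$ is the centered Gaussian density in $x$ with variance $2s^3/3$. For integers $j\ge2$, let
\[
\cK_j(t,x,v)=\cK(t+2/j,\ x-jt,\ v-j).
\]
This describes particles released at $x=-2$ with velocity $j$ at time $-2/j$. The pole lies outside $Q_1\times\R$, so $\cK_j$ solves Kolmogorov's equation in that set.

Let $(t,x)\in Q_1$ and $s=t+2/j\in(0,2)$. Then $\cK_j=\frac{\sqrt3}{2\pi s^2}e^{-S}$, where
\[
S=\frac{(v-j)^2}{4s}+\frac{3d^2}{s^3},\qquad d=x+2-js-\frac{s(v-j)}2 .
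\]
If $s\le1/(2j)$, then $\frac12\le x+2-js\le|d|+s|v-j|/2\le2s^{3/2}S^{1/2}$, so $S\ge1/(16s^3)$. It follows that $s^{-2}e^{-S/2}\le Cj^2$ for all $s\in(0,2)$. Hence
\[
0\le\cK_j\le Cj^2e^{-(v-j)^2/16}\quad\text{on }Q_1\times\R .
\]
Because $\beta\le2$, we have $\jb v^\beta\le C(j^\beta+(v-j)^2)$. The series
\[
u=\sum_{j=2}^\infty e^{-j^\beta}\cK_j
\]
thus converges uniformly to a solution with $0\le u\le Ce^{-c\jb v^\beta}$. It is smooth by hypoellipticity. Its density at time $0$ is
\[
\rho(x)=\int u(0,x,v)\,dv=\sum_{j=2}^\infty\frac{e^{-j^\beta}}{\sqrt{2\pi}\,\ell_j}\,e^{-x^2/(2\ell_j^2)},\qquad\ell_j^2=\frac{16}{3j^3}.
\]
This series may be differentiated term by term, and the derivatives of order $2k$ at $0$ of all its terms have the same sign. Keeping only the term with $j=\lceil k^{1/\beta}\rceil+1$, for which $j^\beta\le9k$, we get
\[
|\rho^{(2k)}(0)|\ge\frac{(2k-1)!!\,e^{-j^\beta}}{\sqrt{2\pi}\,\ell_j^{2k+1}}\ge c^{k+1}k^{k(1+3/\beta)}=c^{k+1}k^{2ks_\beta},\qquad k\ge1 .
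\]
So $\rho$ does not belong to $G^s$ near $0$ for any $s<s_\beta$. When $n>1$, multiply $u(t,x_1,v_1)$ by the heat kernel at time $t+2$ in the variables $v_2,\dots,v_n$. This preserves the equation, the form of the decay estimate, and the density $\rho$.
\end{proof}

\end{document}
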